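\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\supp}{supp}

\title[The invariant subalgebra problem]{The invariant subalgebra problem for automorphisms of the hyperfinite II$_1$ factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the hyperfinite II$_1$ factor $R$ has an automorphism whose only invariant von Neumann subalgebras are $\C$ and $R$. In fact, every aperiodic automorphism of $R$ acquires this property after an inner perturbation. Furthermore, we determine the non-trivial countable groups which act faithfully on $R$ with no other invariant subalgebras: they are exactly those without non-trivial finite normal subgroups. Finally, we prove that each of these groups has continuum many such actions which are outer, mixing and pairwise non-conjugate.
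\end{abstract}

\maketitle

\section{Introduction}

In ergodic theory, a probability measure preserving transformation is called prime if it has no invariant $\sigma$-algebras besides the two obvious ones. Examples include Chacon's transformation, by work of del Junco \cite{dJ}, and Rudolph's mixing transformation with minimal self-joinings \cite{Ru}. In the same way, we call an action $\alpha\colon\Gamma\curvearrowright M$ on a von Neumann algebra \emph{prime} if $\C$ and $M$ are the only unital von Neumann subalgebras $N\subseteq M$ with $\alpha_\gamma(N)=N$ for all $\gamma\in\Gamma$. Equivalently, the orbit of every non-scalar element generates $M$. An automorphism is prime if the $\Z$-action it defines is prime.

The familiar automorphisms of the hyperfinite II$_1$ factor $R$ are far from prime. Those induced by automorphisms of a measured equivalence relation preserve a Cartan subalgebra, see \cite{FM}. Tensor shifts and product type automorphisms have many invariant subalgebras as well. By Connes' classification \cite{Co}, every aperiodic automorphism of $R$ becomes a tensor shift after an inner perturbation. This leads to the invariant subalgebra problem for $R$.

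\begin{question}\label{question}
Does every automorphism of $R$ have an invariant von Neumann subalgebra different from $\C$ and $R$?
\end{question}

The closest earlier results are of three kinds. Marrakchi and Vaes \cite{MV} proved that every outer action of an infinite amenable group on a separable II$_1$ factor has an ergodic cocycle perturbation. This removes the fixed point algebra. Narnhofer, St{\o}rmer and Thirring \cite{NST} studied binary shifts with strong asymptotic anticommutation. Such anticommutation obstructs invariant abelian subalgebras, but a binary shift still has an invariant subalgebra for every ideal of $\mathbb F_2[\Z]$. Lastly, the conjugation invariant subalgebras of $L(\Gamma)$ have been determined for many groups $\Gamma$, see \cite{KP,AJ}. Jiang and Zhou \cite{JZ} did this for the finitary symmetric group, which therefore has a prime action on $R$. These arguments depend on $\Gamma$ being highly non-commutative. We know of no earlier prime action of an abelian group on $R$, and of no earlier answer to Question~\ref{question}. Our first result answers it negatively.

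\begin{theorem}\label{intro-Z}
There is a prime automorphism of $R$. It can be chosen to have countable Lebesgue spectrum on $L^2(R)\ominus\C$.
\end{theorem}

Such an automorphism preserves no Cartan subalgebra, no masa and no non-trivial proper subfactor. Together with Connes' theorem, this determines the outer classes which contain a prime automorphism.

\begin{corollary}\label{intro-perturbation}
Let $\theta\in\Aut(R)$. There is a unitary $u\in R$ such that $\Ad(u)\circ\theta$ is prime if and only if no non-zero power of $\theta$ is inner.
\end{corollary}

For a general group there is an evident obstruction, because the fixed points of a finite normal subgroup form an invariant subalgebra. Our main theorem says that there is no other.

\begin{theorem}\label{intro-main}
For a non-trivial countable group $\Gamma$, the following are equivalent:
\begin{enumerate}
\item[(i)] $\Gamma$ has no non-trivial finite normal subgroup.
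\item[(ii)] $\Gamma$ has a faithful prime action on $R$.
\item[(iii)] $\Gamma$ has continuum many pairwise non-conjugate actions on $R$ which are outer, mixing and prime.
\end{enumerate}
If $\Gamma$ is amenable, these conditions are also equivalent to:
\begin{enumerate}
\item[(iv)] Every outer action of $\Gamma$ on $R$ is cocycle conjugate to a prime action.
\end{enumerate}
\end{theorem}

For the proof we write $R=L(H)$, where $H$ is a locally finite group on which $\Gamma$ acts without proper non-trivial invariant subgroups. The main difficulty is to show that an invariant subalgebra $N\neq\C$ contains a non-trivial group element. We impose Coxeter relations between elements of $H$ and their distant translates. Weak limits of suitable products in $N$ then multiply Fourier coefficients pointwise, and this allows us to isolate a single coefficient.

Pointwise products are used here as in the Schur--Wielandt principle for Schur rings \cite{Wi}. The device of spreading an element over distant coordinates of a wreath product goes back to B.~H.~Neumann and H.~Neumann \cite{NN}.

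Section~\ref{sec-prelim} fixes notation and contains three lemmas on groups. Section~\ref{sec-criterion} gives conditions on an action $\Gamma\curvearrowright H$ which make $\Gamma\curvearrowright L(H)$ prime. Actions satisfying these conditions are constructed in Section~\ref{sec-construction}. The results stated above are deduced in Section~\ref{sec-main}.

\section{Preliminaries}\label{sec-prelim}

We write $e$ for the identity of the acting group $\Gamma$ and $1$ for the identity of any other group. An involution is an element of order exactly two.

Let $H$ be a countable group. We denote the canonical unitaries of $L(H)$ by $u_g$ and its trace by $\tau$. For $x\in L(H)$, set $x_g=\tau(xu_g^*)$ and $\supp(x)=\{g: x_g\neq0\}$. If $H$ is non-trivial, locally finite and ICC, then $L(H)\cong R$.

An action $(\gamma,g)\mapsto\gamma.g$ of $\Gamma$ by automorphisms of $H$ induces an action $\alpha$ on $L(H)$, given by $\alpha_\gamma(u_g)=u_{\gamma.g}$. If every $g\neq1$ has finite stabilizer, then $\alpha$ is mixing. This means that the matrix coefficients of $\Gamma$ on $L^2(L(H))\ominus\C=\ell^2(H\setminus\{1\})$ vanish at infinity.

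We need three facts about finitely generated Coxeter groups, see \cite{Da}. They are linear, and hence residually finite. By Tits' solution of the word problem, a word representing $1$ can be reduced to the empty word by braid moves and deletions of subwords $ss$. Finally, a word which is reduced in a standard parabolic subgroup is reduced in the whole group, and all reduced expressions of an element involve the same set of generators.

\begin{lemma}\label{coxeter}
Let $A$ be a finite group, let $T=T^{-1}\subseteq A\setminus\{1\}$, and let $m\geq2$. There are a finite group $Q$ and embeddings $\iota_1,\iota_2\colon A\to Q$ with $\iota_1(A)\cap\iota_2(A)=\{1\}$ and the following property. For $a_1,\dots,a_{2m}\in A\setminus\{1\}$, the equation
\[
\iota_1(a_1)\iota_2(a_2)\cdots\iota_1(a_{2m-1})\iota_2(a_{2m})=1
\]
holds if and only if $(a_1,\dots,a_{2m})=(a,a^{-1},\dots,a,a^{-1})$ for some $a\in T$.
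\end{lemma}

\begin{proof}
Let $D$ be the Coxeter group with generators $s_a$, $a\in A$, and relations $s_a^2=1$ for all $a$ and $(s_as_b)^m=1$ whenever $a^{-1}b\in T$. The group $A$ acts on $D$ by left translation of the indices. In $D\rtimes A$, put $\iota_1(a)=a$ and $\iota_2(a)=s_1as_1=s_1s_aa$. The two images intersect trivially. With $b_j=a_1\cdots a_j$, the product in the statement equals
\[
s_{b_1}s_{b_2}\cdots s_{b_{2m}}\,b_{2m}.
\]
For the tuple $(a,a^{-1},\dots,a,a^{-1})$ with $a\in T$, this is $(s_as_1)^m=1$.

Conversely, suppose that the product is trivial. Then $b_{2m}=1$, and the word $s_{b_1}\cdots s_{b_{2m}}$ represents $1$ and has no two equal consecutive letters. So a braid move applies to it. That is, it has an alternating subword of length $m$ in two generators $s_b,s_c$ with $b^{-1}c\in T$. This subword represents the longest element of the dihedral group $\langle s_b,s_c\rangle$, an involution of length $m$. The remaining $m$ letters, read cyclically, form a reduced expression of the same element, so they also belong to $\{s_b,s_c\}$. Hence the whole word alternates. Thus $b_j=1$ for even $j$, and $b_j=a_1\in T$ for odd $j$.

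Since $D\rtimes A$ is residually finite, it has a finite quotient $Q$ into which the set of products of at most $2m$ elements of $\iota_1(A)\cup\iota_2(A)$ injects. This quotient has the required properties.
\end{proof}

The next two lemmas provide translates in general position. Both are immediate for $\Gamma=\Z$.

\begin{lemma}\label{aligned}
Let $\Gamma$ be infinite and let $U,Z\subseteq\Gamma$ be finite. There is $t\in\Gamma\setminus Z$ such that, for all $u,u'\in U$, each of the equations $tut^{-1}=u'$ and $tut=u'$ implies $u=u'$.
\end{lemma}

\begin{proof}
Choose $\gamma_1,\gamma_2,\dots$ inductively so that no product $\gamma_{n_1}\cdots\gamma_{n_k}$ with $k\geq1$ and $n_1<\dots<n_k$ lies in $Z$. If the lemma fails, each of these products solves one of the finitely many equations above with $u\neq u'$. By Hindman's finite unions theorem \cite{Hi}, there are then $x,y,z\in\Gamma$ such that $x,y,z,xy,xz,yz,xyz$ all solve the same equation.

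If that equation is $tut^{-1}=u'$, then $xu'x^{-1}=(xy)u(xy)^{-1}=u'=xux^{-1}$. So $u=u'$, a contradiction.

If it is $tut=u'$, rewrite it as $utu^{-1}=t^{-1}c$, where $c=u'u^{-1}$. Whenever $a$, $b$ and $ab$ are solutions, we have $a^{-1}cb^{-1}c=b^{-1}a^{-1}c$, that is, $ab^{-1}a^{-1}=cb^{-1}$. Taking $a=x$ and $b=y,z,yz$ gives $cz^{-1}y^{-1}=cz^{-1}cy^{-1}$. So $c=1$, again a contradiction.
\end{proof}

\begin{lemma}\label{rigid}
Let $\Gamma$ be infinite with no non-trivial finite normal subgroup. Let $E,W\subseteq\Gamma$ be finite and non-empty, and let $r\in\N$. There is a finite set $P\subseteq\Gamma$ with $|P|\geq r$ such that the sets $pW$, $p\in P$, are pairwise disjoint, and such that $\gamma PE=PE$ only for $\gamma=e$.
\end{lemma}

\begin{proof}
We may assume that $E\subseteq W$. Start with any finite $P$ such that $|P|\geq\max(r,2)$ and the sets $pW$ are disjoint. The stabilizer $\Lambda$ of $S=PE$ is finite. Suppose that it contains some $\lambda\neq e$. By Dietzmann's lemma \cite[14.5.7]{Ro}, a finite conjugacy class of torsion elements generates a finite normal subgroup. Hence $\lambda$ has infinitely many conjugates, and so $\lambda pE\neq pE$ for infinitely many $p\in\Gamma$. Choose such a $p$ with $pW$ disjoint from $PW\cup SS^{-1}S$.

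Let $\gamma$ stabilize $S\cup pE$. As $|S|>|E|$, the set $\gamma S$ meets $S$. Therefore $\gamma S\subseteq SS^{-1}S$, which is disjoint from $pE$. It follows that $\gamma S=S$ and $\gamma pE=pE$. So adding $p$ to $P$ replaces $\Lambda$ by a proper subgroup. After finitely many steps the stabilizer is trivial.
\end{proof}

\section{Invariant subalgebras of group factors}\label{sec-criterion}

This section contains the analytic part of the argument. We formulate three conditions on an action of $\Gamma$ on a locally finite group $H$, and show that they force the action on $L(H)$ to be prime. A non-empty finite set $C\subseteq H\setminus\{1\}$ is called a \emph{block} if every translate $\gamma.C$ is equal to $C$ or disjoint from it.

\begin{theorem}\label{criterion}
Let $\Gamma$ act by automorphisms on a countable locally finite group $H$. Assume the following.
\begin{enumerate}
\item[(A)] Let $g\neq1$, let $m\geq2$ satisfy $g^m=1$, and let $F\subseteq H\setminus\{1\}$ be finite. Then there is $t\in\Gamma$ such that $(g\,(t.g)^{-1})^m=1$, and such that every solution of
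\begin{equation}\label{relation}
g_1\,(t.g_2)\,g_3\,(t.g_4)\cdots g_{2m-1}\,(t.g_{2m})=1
\end{equation}
in $F^{2m}$ has the form $(h,h^{-1},\dots,h,h^{-1})$ with $h\in\Gamma.g\cup\Gamma.g^{-1}$.
\item[(B)] Let $C$ be a block and let $g\in C$. Then there are $r\geq1$ and $p_1,\dots,p_r\in\Gamma$ such that the subgroups $\langle p_i.C\rangle$ generate their direct product, and such that $(p_1.g)\cdots(p_r.g)$ is the only element of its $\Gamma$-orbit in $(p_1.C)\cdots(p_r.C)$.
\item[(C)] The orbit of every $g\neq1$ generates $H$.
\end{enumerate}
Then the induced action $\alpha\colon\Gamma\curvearrowright L(H)$ is prime.
\end{theorem}

For the rest of this section, we assume (A)--(C) and fix an invariant von Neumann subalgebra $N\neq\C$. Write $H$ as an increasing union of finite subgroups $H_k$, and let $E_k\colon L(H)\to L(H_k)$ be the trace preserving conditional expectations. They are contractive, and $\|E_k(x)-x\|_2\to0$ for every $x$. Consequently, for fixed $x^{(1)},\dots,x^{(n)}\in L(H)$,
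\begin{equation}\label{truncation}
\sup_{\gamma_1,\dots,\gamma_n\in\Gamma}\Big\|\prod_{j=1}^n\alpha_{\gamma_j}(x^{(j)})-\prod_{j=1}^n\alpha_{\gamma_j}(E_k(x^{(j)}))\Big\|_2\longrightarrow0 .
\end{equation}
We refer to the second product as the truncated product.

\begin{lemma}\label{involution}
Some element of $N$ has an involution in its support.
\end{lemma}

\begin{proof}
Take a non-zero $x\in N$ with $\tau(x)=0$, and let $g\in\supp(x)$. We may assume that $g^2\neq1$. Choose an even $m\geq2$ with $g^m=1$. For $k$ so large that $g\in H_k$, let $t_k$ be given by (A) with $F=H_k\setminus\{1\}$. Put
\[
w_k=\big(g\,(t_k.g)^{-1}\big)^{m/2},\qquad y^{(k)}=\big(x\,\alpha_{t_k}(x^*)\big)^{m/2}\in N.
\]
Then $w_k^2=1$. Suppose that $w_k=1$. The element $(g^{-1}(t_k.g))^{m/2}$ is conjugate to $w_k^{-1}$, so it is trivial too. Concatenating the two words gives a solution of \eqref{relation} with $g_1=g$ and $g_{m+1}=g^{-1}\neq g$, contrary to (A). Hence $w_k$ is an involution.

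Now suppose that $g_1(t_k.g_2)\cdots g_{m-1}(t_k.g_m)=w_k$ with all $g_j\in H_k\setminus\{1\}$. Appending the word which defines $w_k$ gives a solution of \eqref{relation}. By (A), we have $(g_1,\dots,g_m)=(g,g^{-1},\dots,g,g^{-1})$. Since $\tau(x)=0$, the coefficient at $w_k$ of the truncated product for $y^{(k)}$ is therefore $|x_g|^m$. This number is positive and independent of $k$. By \eqref{truncation}, $w_k\in\supp(y^{(k)})$ for large $k$.
\end{proof}

Near an involution, we can multiply Fourier coefficients without leaving $N$.

\begin{lemma}\label{pointwise}
For every involution $g\in H$, there is a set $\Omega_g$ with $g\in\Omega_g\subseteq\Gamma.g$ such that
\[
[x,y,z]_g:=\sum_{h\in\Omega_g}x_hy_hz_h\,u_h\in N\qquad\text{for all }x,y,z\in N.
\]
\end{lemma}

\begin{proof}
Let $t_k$ be given by (A) with $m=2$ and $F=H_k\setminus\{1\}$. Set
\[
\Omega^{(k)}=\{h\in H_k\setminus\{1\}:(h\,(t_k.h)^{-1})^2=1\}.
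\]
For large $k$ we have $g\in\Omega^{(k)}\subseteq\Gamma.g$. After passing to a subsequence, the characteristic functions of these sets converge pointwise to that of a set $\Omega_g$.

We may assume that $x,y,z$ have trace zero. Consider the bounded sequence $\alpha_{t_k}(x)\,y\,\alpha_{t_k}(z)$ in $N$. Let $f\in H_k\setminus\{1\}$. The coefficient of the truncated product at $f$ is the sum of $x_{g_2}y_{g_3}z_{g_4}$ over all $g_2,g_3,g_4\in H_k\setminus\{1\}$ with
\[
f^{-1}\,(t_k.g_2)\,g_3\,(t_k.g_4)=1.
\]
The orbit $\Gamma.g$ consists of involutions. So by (A), this coefficient is $x_fy_fz_f$ if $f\in\Omega^{(k)}$, and zero otherwise. By \eqref{truncation}, any weak cluster point $v\in N$ of the sequence satisfies $v-\tau(v)1=[x,y,z]_g$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{criterion}]
By Lemma~\ref{involution}, there are a self-adjoint $x\in N$ and an involution $g$ with $x_g\neq0$. The coefficients $x_h$ with $h\in\Omega_g$ are real and square summable. Rescale $x$ so that their maximal modulus is $1$. Repeated use of Lemma~\ref{pointwise} gives
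\[
\sum_{h\in\Omega_g}x_h^{3^n}u_h\in N\qquad\text{for all }n\geq1.
\]
As $n\to\infty$, these elements converge in $\|\cdot\|_2$ to the finite sum of the terms $x_hu_h$ with $h\in\Omega_g$ and $|x_h|=1$. This sum lies in $L^2(N)\cap L(H)=N$. So $N$ has a non-zero element whose support is a finite set of involutions. Among all such elements, choose $v$ with $C=\supp(v)$ of minimal cardinality.

The set $C$ is a block. Indeed, if $c\in C\cap\gamma.C$, then $[v,v,\alpha_\gamma(v)]_c$ is a non-zero element of $N$ supported in $C\cap\gamma.C$. Minimality gives $\gamma.C=C$.

Fix $c\in C$ and take $p_1,\dots,p_r$ as in (B). Put
\[
z=\alpha_{p_1}(v)\cdots\alpha_{p_r}(v)\in N,\qquad h=(p_1.c)\cdots(p_r.c).
\]
Then $h$ is an involution, $z_h=v_c^r\neq0$, and $\supp(z)\cap\Gamma.h=\{h\}$. Hence $[z,z,z]_h=z_h^3u_h$, and so $u_h\in N$. Since $N$ is invariant, (C) yields $N=L(H)$.
\end{proof}

\section{Actions on locally finite groups}\label{sec-construction}

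Throughout this section, $\Gamma$ is countably infinite and has no non-trivial finite normal subgroup. We build an action satisfying (A)--(C) out of finite pieces of shift actions.

For a finite group $Q$, let $Q^{(\Gamma)}$ be the group of finitely supported functions $\Gamma\to Q$, with the action $(\gamma.f)(x)=f(\gamma^{-1}x)$. For finite $W\subseteq\Gamma$, we regard $Q^W$ as the subgroup of functions supported in $W$.

\begin{definition}
A \emph{stage} is a pair $(Q,W)$, where $Q$ is a finite group and $W\subseteq\Gamma$ is a finite set containing $e$. An \emph{extension} of $(Q,W)$ is a stage $(Q',W')$ together with an injective homomorphism $\varphi\colon Q^W\to(Q')^{W'}$ such that
\begin{equation}\label{extension}
\gamma.f=f'\iff\gamma.\varphi(f)=\varphi(f')\qquad\text{for all }f,f'\in Q^W,\ \gamma\in\Gamma.
\end{equation}
\end{definition}

Extensions can be composed, and enlarging $Q$ or $W$ gives an extension. The essential point is that $\varphi$ need not extend to a homomorphism on $Q^{(\Gamma)}$. Our basic example is the following.

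\begin{lemma}\label{spread}
Let $(Q,W)$ be a stage, and let $P\subseteq\Gamma$ be a finite set such that the sets $Wp^{-1}$, $p\in P$, are pairwise disjoint. Let $\iota_p\colon Q\to Q'$, $p\in P$, be embeddings into a finite group. Assume that for some $p_0\in P$, the group $\iota_{p_0}(Q)$ intersects every $\iota_p(Q)$ with $p\neq p_0$ trivially. Then
\[
\varphi(f)(x)=\prod_{p\in P}\iota_p(f(xp))
\]
defines an extension $(Q',W')$ of $(Q,W)$ for every finite $W'\supseteq WP^{-1}\cup\{e\}$.
\end{lemma}

\begin{proof}
If $f$ is supported in a left translate of $W$, then at most one factor in the product is non-trivial. So the formula makes sense for all such $f$, commutes with the action of $\Gamma$, and is a homomorphism on $Q^W$. Moreover, any such $f$ can be recovered from the values of $\varphi(f)$ which lie in $\iota_{p_0}(Q)\setminus\{1\}$. This gives injectivity and \eqref{extension}.
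\end{proof}

We now treat the three conditions in turn.

\begin{lemma}\label{stepA}
Let $(Q,W)$ be a stage, let $g\in Q^W\setminus\{1\}$ satisfy $g^m=1$ with $m\geq2$, and let $Z\subseteq\Gamma$ be finite. There are $t\in\Gamma\setminus Z$ and an extension $\varphi\colon Q^W\to(Q')^{W'}$ with $t.\varphi(Q^W)\subseteq(Q')^{W'}$ such that the conclusion of {\rm(A)} holds in $(Q')^{(\Gamma)}$ for $t$, the element $\varphi(g)$ and $F=\varphi(Q^W)\setminus\{1\}$.
\end{lemma}

\begin{proof}
We first make all of $Q^W$ visible in a single coordinate. Put $V=WW^{-1}W$, $A=Q^V$ and $U=WV^{-1}$, and define
\[
\rho\colon Q^{(\Gamma)}\to A^{(\Gamma)},\qquad\rho(f)(x)=(x^{-1}.f)|_V.
\]
This is an injective equivariant homomorphism. It maps $Q^W$ into $A^U$, and $\rho(f)(e)=f$ for $f\in Q^W$.

Let $T\subseteq A$ consist of the non-trivial values of $\rho(g)$ and their inverses. Then $a^m=1$ for all $a\in T$. If $(x^{-1}.g)|_V$ is non-trivial and supported in $W$, then $x^{-1}W$ meets $W$ and is therefore contained in $V$. In that case $(x^{-1}.g)|_V=x^{-1}.g$. Hence
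\begin{equation}\label{values}
T\cap Q^W\subseteq\Gamma.g\cup\Gamma.g^{-1}.
\end{equation}

Let $\iota_1,\iota_2\colon A\to Q'$ be given by Lemma~\ref{coxeter}. Choose $t\notin Z\cup UU^{-1}\cup U^{-1}U$ as in Lemma~\ref{aligned}. By Lemma~\ref{spread}, applied to $(A,U)$ and $P=\{e,t\}$, the formula
\[
\varphi(f)(x)=\iota_1\big(\rho(f)(x)\big)\,\iota_2\big(\rho(f)(xt)\big)
\]
defines an extension of $(Q,W)$. We take $W'$ large enough that $t.\varphi(Q^W)\subseteq(Q')^{W'}$. Note that
\[
(t.\varphi(f))(x)=\iota_1\big(\rho(f)(t^{-1}x)\big)\,\iota_2\big(\rho(f)(t^{-1}xt)\big).
\]
Since $t^{\pm1}\notin U$, we have $\varphi(f)(e)=\iota_1(f)$ and $(t.\varphi(f))(e)=\iota_2(f)$. Evaluate \eqref{relation} at $e$. Lemma~\ref{coxeter}, together with \eqref{values} and \eqref{extension}, shows that every solution in $F^{2m}$ has the required form.

It remains to prove that $\big(\varphi(g)\,(t.\varphi(g))^{-1}\big)^m$ is trivial at every $x\in\Gamma$. Consider the four arguments $x$, $xt$, $t^{-1}x$ and $t^{-1}xt$. As $t\notin UU^{-1}\cup U^{-1}U$, at most two of them lie in $U$. If two do, they are either $x$ and $t^{-1}xt$, or $xt$ and $t^{-1}x$. In both cases the two arguments are equal, by the choice of $t$. So the value of $\varphi(g)\,(t.\varphi(g))^{-1}$ at $x$ is one of
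\[
1,\qquad\iota_1(a),\qquad\iota_2(a),\qquad\big(\iota_1(a)\iota_2(a)^{-1}\big)^{\pm1},
\]
with $a\in T$. Each of these has trivial $m$-th power.
\end{proof}

\begin{lemma}\label{stepB}
For every finite group $Q$, the action $\Gamma\curvearrowright Q^{(\Gamma)}$ satisfies {\rm(B)}.
\end{lemma}

\begin{proof}
Let $C$ be a block, let $g\in C$, and let $E$ be the union of the supports of the elements of $C$. By Lemma~\ref{rigid}, there is a non-empty finite $P$ such that the sets $pEE^{-1}$, $p\in P$, are disjoint and $PE$ has trivial stabilizer.

Call $x,y\in\Gamma$ close if $x^{-1}y\in E^{-1}E$. This relation is invariant under left translation. The sets $pE$ are disjoint, and two points of $PE$ are close exactly when they lie in the same $pE$. In particular, the subgroups $\langle p.C\rangle$ generate their direct product. Moreover, the factors of a product $\prod_{p\in P}p.c_p$ with $c_p\in C$ are its restrictions to the closeness classes of its support.

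Let $h=\prod_{p\in P}p.g$, and suppose that $\gamma.h=\prod_{p\in P}p.c_p$. Comparing factors, we find for every $p\in P$ some $q\in P$ with $\gamma p.g=q.c_q$. Thus $q^{-1}\gamma p$ maps $g$ into $C$. As $C$ is a block, $q^{-1}\gamma p$ stabilizes $C$, and hence $E$. So $\gamma pE=qE$. It follows that $\gamma PE=PE$, whence $\gamma=e$.
\end{proof}

\begin{lemma}\label{stepC}
Let $(Q,W)$ be a stage and let $g\in Q^W\setminus\{1\}$. There is an extension $\varphi\colon Q^W\to(Q')^{W'}$ such that $\varphi(Q^W)$ is contained in the subgroup generated by $\Gamma.\varphi(g)\cap(Q')^{W'}$.
\end{lemma}

\begin{proof}
Let $Q'=\Alt(4|Q|)$, a non-abelian simple group. Let $\iota,\iota'\colon Q\to Q'$ be given by two and by four copies of the regular action, respectively. Counting fixed points shows that $\iota'(Q)$ intersects every conjugate of $\iota(Q)$ trivially.

Put $E=\supp(g)^{-1}$. By Lemma~\ref{rigid}, there is a finite $P$ with $|P|>|Q'|$ such that the sets $pW^{-1}$ are disjoint and $PE$ has trivial stabilizer. Let $\iota_{p_0}=\iota'$ for one $p_0\in P$, and let the other $\iota_p$ run through all conjugates of $\iota$, with repetitions allowed. Let $\varphi$ be as in Lemma~\ref{spread}. The values of $\varphi(g)$ include a non-trivial conjugacy class, so they generate $Q'$. The support $Y=(PE)^{-1}$ of $\varphi(g)$ is not invariant under any non-trivial right translation.

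Let $S\subseteq(Q')^{(\Gamma)}$ be the subgroup generated by $\Gamma.\varphi(g)$. It projects onto every coordinate. By Goursat's lemma, its projection to two coordinates $x\neq y$ is either all of $Q'\times Q'$ or the graph of an automorphism. In the second case, $\gamma x\in Y$ if and only if $\gamma y\in Y$, for every $\gamma\in\Gamma$. This means that $Yx^{-1}y=Y$, which is impossible. A subgroup of a finite product of finite perfect groups which projects onto all pairs of factors is the whole product, see \cite[Lemma~3.3]{Ri}. So $S$ projects onto every finite set of coordinates.

Fix $y\in Y$. Choose $f\in S$ which is trivial on $Y\setminus\{y\}$ and whose value at $y$ does not commute with $\varphi(g)(y)$. The commutator of $f$ and $\varphi(g)$ has support $\{y\}$, and its $S$-conjugates generate $(Q')^{\{y\}}$. As $S$ is $\Gamma$-invariant, $S=(Q')^{(\Gamma)}$. Finitely many translates of $\varphi(g)$ thus generate a subgroup containing $\varphi(Q^W)$. We choose $W'$ to contain their supports.
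\end{proof}

\begin{proposition}\label{limit}
There is an action of $\Gamma$ on a non-trivial, countable, locally finite ICC group $H$ which satisfies {\rm(A)--(C)} and in which every $g\neq1$ has finite stabilizer. The induced action on $L(H)$ is outer.
\end{proposition}

\begin{proof}
Enumerate $\Gamma=\{\gamma_1,\gamma_2,\dots\}$ and start with $(Q_1,W_1)=(\Alt(5),\{e\})$. Given $(Q_k,W_k)$, put $H_k=Q_k^{W_k}$. We obtain $(Q_{k+1},W_{k+1})$ by the following finite sequence of extensions, identifying $H_k$ with its image at each step.
\begin{enumerate}
\item Apply Lemma~\ref{stepA} for every $g\in H_k\setminus\{1\}$ and every $2\leq m\leq k$ with $g^m=1$.
\item For every block $C\subseteq H_k$ and every $g\in C$, take $p_1,\dots,p_r$ from Lemma~\ref{stepB}. Enlarge $W$ so that all $p_i.C$ lie in $Q^W$.
\item Apply Lemma~\ref{stepC} for every $g\in H_k\setminus\{1\}$.
\item Enlarge $W$ so that $\gamma_i\in W$ and $\gamma_i.H_k\subseteq Q^W$ for all $i\leq k$. Enlarge $Q$ to an alternating group of degree at least $k+5$.
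\end{enumerate}

Let $H=\bigcup_kH_k$. For $f\in H$ and $\gamma\in\Gamma$, the translate $\gamma.f$, computed in $Q_k^{(\Gamma)}$, lies in $H_k$ for all large $k$, by (4). By \eqref{extension}, it does not depend on $k$. This defines an action of $\Gamma$ by automorphisms of $H$.

Again by \eqref{extension}, for $f,f'\in H_k$ the equation $\gamma.f=f'$ holds in $H$ if and only if it holds in $Q_k^{(\Gamma)}$. The same is true at the intermediate stages. Hence non-trivial elements have finite stabilizers, and the property of being a block does not depend on the stage. Also, the conclusions obtained in (1)--(3) remain valid in $H$. This proves (A)--(C).

For $n\geq5$, non-trivial conjugacy classes of $\Alt(n)$ have at least $n$ elements. So the conjugacy class in $H_k$ of a fixed $f\neq1$ becomes arbitrarily large, and $H$ is ICC.

Finally, suppose that $\alpha_\gamma=\Ad(v)$ for some $\gamma\neq e$ and some unitary $v\in L(H)$. Then $u_{\gamma.h}\,v\,u_h^*=v$ for all $h\in H$. So for each $a\in H$, the coefficients of $v$ are constant on the set $\{(\gamma.h)\,a\,h^{-1}:h\in H\}$. Take $k$ with $a\in H_k$ and $\gamma\in W_k$. As $h$ runs through $Q_k^{\{e\}}$, the values of $(\gamma.h)\,a\,h^{-1}$ at $e$ run through $Q_k$. Since $|Q_k|\to\infty$, the set is infinite. Square summability gives $v_a=0$ for all $a$, which is absurd.
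\end{proof}

\section{Prime actions on the hyperfinite II$_1$ factor}\label{sec-main}

Proposition~\ref{limit} and Theorem~\ref{criterion} give an outer, mixing, prime action on $L(H)\cong R$ for every group considered in Section~\ref{sec-construction}. We first note the case of a single automorphism.

\begin{proof}[Proof of Theorem~\ref{intro-Z}]
Take $\Gamma=\Z$. It acts freely on $H\setminus\{1\}$, because stabilizers are finite. There are infinitely many orbits, since the orders of the elements of $H$ are unbounded. So $\ell^2(H\setminus\{1\})$ is a countably infinite multiple of the regular representation of $\Z$.
\end{proof}

To tell actions apart, we say that $\alpha\colon\Gamma\curvearrowright R$ is asymptotically abelian along a sequence $(t_k)$ in $\Gamma$ if $\|[\alpha_{t_k}(x),y]\|_2\to0$ for all $x,y\in R$. For a fixed sequence, this property is invariant under conjugation by $\Aut(R)$.

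\begin{proposition}\label{continuum}
Let $\Gamma$ be countably infinite with no non-trivial finite normal subgroup. Then $\Gamma$ has continuum many pairwise non-conjugate outer, mixing, prime actions on $R$.
\end{proposition}

\begin{proof}
We carry out the construction in Proposition~\ref{limit} along a binary tree. Fix an involution $g$ and an element $b$ of order three in $H_1=\Alt(5)$. After each round, replace each of the finitely many current stages by two copies of itself. Then go through all ordered pairs of distinct nodes of this level.

For such a pair, with current stages $(Q,W)$ and $(\tilde Q,\tilde W)$, proceed as follows. Apply Lemma~\ref{stepA} to the first stage, with the element $g$, with $m=2$ and with $Z=\tilde W\tilde W^{-1}$. Using the resulting $t$, enlarge $\tilde W$ to $\tilde W\cup t\tilde W$. At the second node, $\tilde Q^{\tilde W}$ commutes with its translate by $t$. At the first node, $b$ does not commute with $t.b$. Otherwise $(b,b,b^{-1},b^{-1})$ would solve \eqref{relation}, and this tuple is not of the permitted form.

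The proof of Proposition~\ref{limit} applies to every infinite branch, so every branch gives an outer, mixing, prime action on $R$. For two distinct branches, the construction provides a sequence $(t_k)$ along which the second action is asymptotically abelian. For the first action, $\|[\alpha_{t_k}(u_b),u_b]\|_2=\sqrt2$ for all $k$. Hence the two actions are not conjugate.
\end{proof}

For the remaining statements we use the theorem of Ocneanu \cite{Oc}, due to Connes \cite{Co} in the case of $\Z$: any two outer actions of a countable amenable group on $R$ are cocycle conjugate.

\begin{proof}[Proof of Theorem~\ref{intro-main}]
A non-trivial group satisfying (i) is infinite, so (i) implies (iii) by Proposition~\ref{continuum}. Outer actions are faithful, so (iii) implies (ii).

Let $\alpha$ be a faithful action on $R$, and let $K\neq\{e\}$ be a finite normal subgroup of $\Gamma$. The fixed point algebra $R^K$ is $\Gamma$-invariant and different from $R$. If $R^K=\C$, then every projection $p\in R$ satisfies
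\[
p\leq\sum_{k\in K}\alpha_k(p)=|K|\,\tau(p)1.
\]
This fails when $0<\tau(p)<1/|K|$. So $\alpha$ is not prime, and (ii) implies (i).

Now let $\Gamma$ be amenable. By Ocneanu's theorem, (iii) implies (iv). Every countable group has an outer action on $R$, and outerness is preserved under cocycle conjugacy. Hence (iv) implies (ii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{intro-perturbation}]
If no non-zero power of $\theta$ is inner, apply Theorem~\ref{intro-main}~(iv) to $\Gamma=\Z$.

Conversely, suppose that $\beta=\Ad(u)\circ\theta$ is prime and that $\theta^n$ is inner for some $n\geq1$. Then $\beta^n=\Ad(v)$ for a unitary $v\in R$. Since $\beta$ commutes with $\beta^n$ and $R$ is a factor, $\beta(v)$ is a scalar multiple of $v$. The abelian von Neumann algebra generated by $v$ is thus $\beta$-invariant, so $v$ is a scalar and $\beta$ has finite order. The identity is not prime, and by Theorem~\ref{intro-main} no non-trivial finite group has a faithful prime action on $R$. This contradiction finishes the proof.
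\end{proof}

\begin{thebibliography}{NST}

\bibitem[AJ]{AJ} T. Amrutam and Y. Jiang, \emph{On invariant von Neumann subalgebras rigidity property}, J. Funct. Anal. \textbf{284} (2023).

\bibitem[Co]{Co} A. Connes, \emph{Outer conjugacy classes of automorphisms of factors}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{8} (1975), 383--419.

\bibitem[Da]{Da} M. W. Davis, \emph{The geometry and topology of Coxeter groups}, Princeton University Press, 2008.

\bibitem[dJ]{dJ} A. del Junco, \emph{A simple measure-preserving transformation with trivial centralizer}, Pacific J. Math. \textbf{79} (1978), 357--362.

\bibitem[FM]{FM} J. Feldman and C. C. Moore, \emph{Ergodic equivalence relations, cohomology, and von Neumann algebras. II}, Trans. Amer. Math. Soc. \textbf{234} (1977), 325--359.

\bibitem[Hi]{Hi} N. Hindman, \emph{Finite sums from sequences within cells of a partition of $N$}, J. Combin. Theory Ser. A \textbf{17} (1974), 1--11.

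\bibitem[JZ]{JZ} Y. Jiang and X. Zhou, \emph{An example of an infinite amenable group with the ISR property}, Math. Z. \textbf{307} (2024).

\bibitem[KP]{KP} M. Kalantar and N. Panagopoulos, \emph{On invariant subalgebras of group $C^*$ and von Neumann algebras}, Ergodic Theory Dynam. Systems \textbf{43} (2023).

\bibitem[MV]{MV} A. Marrakchi and S. Vaes, \emph{Ergodic states on type III$_1$ factors and ergodic actions}, J. Reine Angew. Math. \textbf{809} (2024).

\bibitem[NST]{NST} H. Narnhofer, E. St{\o}rmer and W. Thirring, \emph{$C^*$-dynamical systems for which the tensor product formula for entropy fails}, Ergodic Theory Dynam. Systems \textbf{15} (1995), 961--968.

\bibitem[NN]{NN} B. H. Neumann and H. Neumann, \emph{Embedding theorems for groups}, J. London Math. Soc. \textbf{34} (1959), 465--479.

\bibitem[Oc]{Oc} A. Ocneanu, \emph{Actions of discrete amenable groups on von Neumann algebras}, Lecture Notes in Math. 1138, Springer, 1985.

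\bibitem[Ri]{Ri} K. A. Ribet, \emph{On $\ell$-adic representations attached to modular forms}, Invent. Math. \textbf{28} (1975), 245--275.

\bibitem[Ro]{Ro} D. J. S. Robinson, \emph{A course in the theory of groups}, second edition, Springer, 1996.

\bibitem[Ru]{Ru} D. J. Rudolph, \emph{An example of a measure preserving map with minimal self-joinings, and applications}, J. Analyse Math. \textbf{35} (1979), 97--122.

\bibitem[Wi]{Wi} H. Wielandt, \emph{Finite permutation groups}, Academic Press, 1964.

\end{thebibliography}

\end{document}
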